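# Residual intersections without the condition $G_s$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every residual intersection of an ideal with sliding depth in a Cohen–Macaulay local ring is Cohen–Macaulay. This answers a question of Huneke and Ulrich from 1988. We also determine the generators, canonical module and Hilbert series of these residual intersections. We then prove the duality conjecture of Eisenbud and Ulrich, and their Jacobian formula for the socle without the assumption of reducedness. A counterexample shows that the formula for the generators does not hold for arbitrary ideals, contrary to a conjecture of Bouça and Hassanzadeh.

## 1. Introduction

Let $(R,\mathfrak m)$ be a Cohen–Macaulay local ring of dimension $d$, and let $I=(f_1,\dots,f_n)$ be a proper ideal of height $g$. For $s\ge g$, an *$s$-residual intersection* of $I$ is a proper ideal
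$$K=J:I,\qquad J=(a_1,\dots,a_s)\subset I,\qquad \operatorname{ht}K\ge s .$$
Put $t=s-g$. Since $V(J)=V(I)\cup V(K)$, the ideal $J$ has height $g$.

Except in §5 we assume $g\ge1$. For Cohen–Macaulayness and duality this loses nothing: passing to $R[[x]]$, $(I,x)$, $(J,x)$ raises $g$ and $s$ by one and changes neither $R/K$ nor the modules $I^u/JI^{u-1}$.

We write $Z_i,B_i,H_i$ for Koszul cycles, boundaries and homology, and use upper indices for the Koszul cochain complex. Thus $Z^j(\mathbf f)\cong Z_{n-j}(\mathbf f)$. The ideal $I$

- is *strongly Cohen–Macaulay* if all nonzero $H_i(\mathbf f)$ are Cohen–Macaulay;
- has *sliding depth* if $\operatorname{depth}H_i(\mathbf f)\ge d-n+i$ for all $i$;
- satisfies $G_s$ if $\mu(I_P)\le\operatorname{ht}P$ for all primes $P\supset I$ of height $<s$.

### Previous results

The problem of when $R/K$ is Cohen–Macaulay goes back to Artin and Nagata [AN]. The classical results of Huneke [Hu], Herzog–Vasconcelos–Villarreal [HVV] and Ulrich [U] assume $G_s$, which allows an induction on $s$. Huneke and Ulrich removed $G_s$ for ideals in the linkage class of a complete intersection, and asked:

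> **Question** [HU, 5.7]. If $I$ is strongly Cohen–Macaulay, or even just has sliding depth, is every residual intersection of $I$ Cohen–Macaulay?

Hassanzadeh [Ha1] proved this when $I/J$ is locally cyclic in codimension $s$. Chardin, Naéliton and Tran [CNT] proved it under the stronger condition
$$\mathrm{SD}_1:\quad\operatorname{depth}H_i(\mathbf f)\ge\min\{d-g,\ d-n+i+1\},$$
which covers strongly Cohen–Macaulay ideals. They found the canonical module under a still stronger condition $\mathrm{SD}_2$. The sliding depth case is recorded as open in [Ha2].

Write $a_k=\sum_i c_{ik}f_i$. The *Koszul–Fitting ideal* $\operatorname{Kitt}(J,I)\subset K$ of Bouça and Hassanzadeh [BH] is generated by the coordinates of the images of the modules $Z^j(\mathbf f)$ under the maps $\bigwedge^jR^n\to\bigwedge^jR^s$ induced by $(c_{ik})$. They identified it with the "disguised residual intersection", which Hassanzadeh and Naéliton had conjectured to equal $K$ under sliding depth [HN, Conjecture 5.9]. Equality was known under $\mathrm{SD}_1$ and for $s\le g+1$ [BH], and under $G_s$ together with a residual $S_2$ condition [T].

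### The structure theorem

We use Hassanzadeh's depth condition on cycles, in the form
$$(\mathrm D_r):\qquad \operatorname{depth}Z^j(\mathbf f)\ge d-j+1\quad\text{for }1\le j\le r .$$

Let $S=R[T_1,\dots,T_n]$. Let $\mathcal Z$ be the approximation complex of $I$ [HSV], with terms $Z_i(\mathbf f)\otimes_RS(-i)$. It is a differential graded algebra with $H_0(\mathcal Z)=\operatorname{Sym}(I)$. If $R$ has a canonical module, put
$$\Omega=\operatorname{Ext}_S^{n-1}(\mathcal Z,\ \omega_R\otimes_RS(-n)).$$
This is a graded $\operatorname{Sym}(I)$-module that does not involve $J$. It is the canonical module of the Rees algebra whenever $\mathcal Z$ resolves that algebra.

**Theorem A.** *Let $K=J:I$ be any $s$-residual intersection, and suppose that $I$ satisfies $(\mathrm D_{s-1})$.*

1. *$K=\operatorname{Kitt}(J,I)$.*
2. *$H^i_{\mathfrak m}(R/K)\cong H^{i+1}_{\mathfrak m}(Z^s(\mathbf f))$ for $0\le i<d-s$. In particular, $R/K$ is Cohen–Macaulay of codimension $s$ if and only if $I$ satisfies $(\mathrm D_s)$.*
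3. *If $(\mathrm D_s)$ holds, $s\ge2$, and $R$ has a canonical module, then $\omega_{R/K}\cong\Omega_s/J\Omega_{s-1}$, where $J\subset\operatorname{Sym}^1(I)$.*
4. *Suppose that $R$ is positively graded over a field, with the hypotheses imposed at its homogeneous maximal ideal, and that $f_i,a_k$ are homogeneous of degrees $e_i,\delta_k$. Grade $Z^j(\mathbf f)$ as a submodule of $\bigwedge^j\big(\bigoplus R(e_i)\big)$. Then the Hilbert series $\mathrm{HS}_K(z)$ is the coefficient of $y^s$ in*
$$\frac{\prod_{k=1}^s(z^{\delta_k}+y)}{\prod_{i=1}^n(1+z^{-e_i}y)}\ \sum_j \mathrm{HS}_{Z^j(\mathbf f)}(z)\,y^j .$$

**Corollary 1.1.** *If $I$ has sliding depth, then every $s$-residual intersection $K=J:I$ is Cohen–Macaulay of codimension $s$. Moreover $\mu(J)=s$, and all parts of Theorem A apply.*

This answers the Huneke–Ulrich question and proves the Hassanzadeh–Naéliton conjecture. The expected formula $\omega_{R/K}\cong\operatorname{Sym}^{t+1}(I/J)$ can fail under sliding depth [EU, Example 6.6], and Theorem A(3) replaces it.

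The hypothesis $(\mathrm D_s)$ is also necessary in the classical situation.

**Corollary 1.2.** *Suppose that $R/\mathfrak m$ is infinite, $s\le d$, and $I$ satisfies $G_s$. Then $(\mathrm D_s)$ holds if and only if every $i$-residual intersection of $I$ is Cohen–Macaulay of codimension $i$, for $g\le i\le s$.*

### Duality and the socle

Consider the condition
$$(\mathrm P_w):\qquad \operatorname{depth}R/I^j\ge d-g-j+1\quad\text{for }1\le j\le w .$$
For Gorenstein $R$, Eisenbud and Ulrich proved that $G_s$ and $(\mathrm P_t)$ make $I^u/JI^{u-1}$ dual to $I^{t+1-u}/JI^{t-u}$. They conjectured that $G_{s-1}$ suffices [EU, Conjecture 2.3]. This was known for $t=1$ (van Straten, Huneke) and for ideals with a suitable deformation [EU, Theorem 2.1 and Corollary 2.7]. For strongly Cohen–Macaulay ideals, [CNT] gives an analogous duality for symmetric powers.

**Theorem B.** *Let $R$ be Gorenstein and let $K=J:I$ be an $s$-residual intersection. Let $u,v\ge1$ satisfy $u+v=t+1$, and put $w=\max\{u,v\}$. Assume one of the following:*

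1. *$I$ satisfies $G_{s-1}$ and $(\mathrm P_t)$;*
2. *$I$ satisfies $G_{g+w-1}$ and $(\mathrm P_w)$, and $I_P$ is strongly Cohen–Macaulay for all primes $P\supset I$ of height $<s$.*

*Then $I^u/JI^{u-1}$ is zero or Cohen–Macaulay of codimension $s$, and*
$$I^u/JI^{u-1}\cong\operatorname{Ext}^s_R(I^v/JI^{v-1},R).$$
*In case (1), $\operatorname{ht}K=s$ and the right side is $\operatorname{Hom}_R(I^v/JI^{v-1},\omega_{R/K})$. Thus the Eisenbud–Ulrich conjecture holds.*

Without $G_s$, multiplication into $I^{t+1}/JI^t$ need not be a perfect pairing [EU, Example 6.4], and we make no claim about that map.

**Theorem C.** *Let $R=k[x_1,\dots,x_d]$ with $\operatorname{char}k=0$. Let $I$ be a homogeneous ideal of height $g$ satisfying $G_d$ and $(\mathrm P_t)$, where $t=d-g$. Let $J\subset I$ be generated by $d$ forms of the same degree $\delta$, and suppose that $K=J:I$ is a $d$-residual intersection. Then the Jacobian determinant $\Delta$ of these forms lies in $I^{t+1}$ and generates the socle of $I^{t+1}/JI^t\cong\omega_{R/K}$.*

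In [EU, Theorem 7.10 and Proposition 7.12] this is proved when $I$ is principal, and when $I$ is reduced with $\mu(I_P)\le\operatorname{ht}P-1$ for $g<\operatorname{ht}P<d$. The general statement is suggested there on the basis of examples.

### Method

Instead of adding the $a_k$ one at a time, we study their whole Koszul complex. Theorem A comes from the degeneration of a spectral sequence (Lemma 3.1). Theorem B comes from a duality that holds for every ideal (Proposition 6.1).

Several ingredients have predecessors. The transfer of depth conditions from $I$ to $J$ appears in [HN] when $I$ has sliding depth and $\operatorname{depth}R/I\ge d-s$. The complex in §4 is a form of Hassanzadeh's residual approximation complex [Ha1]. Koszul self-duality is used for $t=1$ in [SW], and the complex $F_{t+1}$ of §6 appears in [BW].

## 2. Depth

All complexes have finitely generated total homology. We put $\operatorname{depth}X=\inf\{i:H^i_{\mathfrak m}(X)\ne0\}$, where homological degree $i$ is cohomological degree $-i$. In particular $\operatorname{depth}0=\infty$. We say that $X$ *vanishes in codimension $<c$* if $X_P$ is exact for all primes $P$ of height $<c$.

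We use the usual depth inequalities for exact sequences and triangles, and the following standard facts.

- **(F1)** If $\operatorname{depth}X_i\ge c+i$ for all $i$, or if $\operatorname{depth}H_i(X)\ge c+i$ for all $i$, then $\operatorname{depth}X\ge c$.
- **(F2)** If $X$ has homology of finite length and $\operatorname{depth}X\ge c$, then $H_i(X)=0$ for $i>-c$.
- **(F3)** If $\omega_R$ exists, then $\operatorname{depth}X\ge c$ if and only if $\operatorname{Ext}_R^i(X,\omega_R)=0$ for $i>d-c$.
- **(F4)** If $H_i(X)=0$ for $i<p$ and $X$ vanishes in codimension $<c$, then $\operatorname{Ext}_R^i(X,R)=0$ for $i<p+c$.
- **(F5)** If a module $M$ has depth $\ge d-c$, then $\operatorname{depth}M_P\ge\operatorname{ht}P-c$ for every prime $P$. In particular, its associated primes have height $\le c$.

**Lemma 2.1.** *Condition $(\mathrm D_{g-1})$ always holds. Sliding depth implies $(\mathrm D_r)$ for all $r$.*

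*Proof.* For $1\le j<g$, the Koszul cochain complex gives $Z^j=B^j$ a free resolution of length $j-1$. This proves the first claim.

Sliding depth says that $\operatorname{depth}H^j\ge d-j$. We descend from $Z^n=R$. If $j\ge2$ and $\operatorname{depth}Z^j\ge d-j+1$, then $0\to B^j\to Z^j\to H^j\to0$ gives $\operatorname{depth}B^j\ge d-j+1$. Hence the syzygy $Z^{j-1}$ of $B^j$ has depth $\ge d-j+2$. ∎

## 3. Lifting Koszul cocycles

Let $\Lambda_\eta$ and $\Lambda_\epsilon$ be the exterior algebras over $R$ on $\eta_1,\dots,\eta_n$ and on $\epsilon_1,\dots,\epsilon_s$. Let $L$ be the exterior algebra on all these generators, with differential given by left multiplication by
$$\theta=\sum_i f_i\eta_i+\sum_k a_k\epsilon_k .$$
Thus $L$ is the Koszul cochain complex of $(\mathbf f,\mathbf a)$, and $L/(\eta)$ is that of $\mathbf a$.

Let $\sigma$ be the algebra automorphism of $L$ that fixes each $\epsilon_k$ and sends $\eta_i$ to $\eta_i+\sum_kc_{ik}\epsilon_k$. It carries $\sum f_i\eta_i$ to $\theta$, so it induces isomorphisms
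$$\bigoplus_{p\ge0} Z^{j-p}(\mathbf f)\otimes\Lambda^p_\epsilon\ \cong\ Z^j(L).\tag{3.1}$$
Setting $\eta=0$ in (3.1) shows that
$$\operatorname{Kitt}(J,I)=\operatorname{im}\big(Z^s(L)\to\Lambda_\epsilon^s=R\big).\tag{3.2}$$

Put $W^j=\{z\in Z^j(\mathbf a):Iz\subset B^j(\mathbf a)\}$. Since $Z^s(\mathbf a)=R$ and $B^s(\mathbf a)=J$, we have $W^s=K$. We write $\Gamma_K$ for the submodule of elements killed by a power of $K$.

**Lemma 3.1.** *Suppose that $\Gamma_KH^q(\mathbf a)=0$ for all $q<j$. Then the filtration of $Z^j(L)$ induced by the powers of the ideal $(\eta)$ has graded pieces*
$$\operatorname{gr}^0=W^j,\qquad \operatorname{gr}^p=\Lambda^p_\eta\otimes Z^{j-p}(\mathbf a)\quad(p\ge1).$$

*Proof.* The filtration of $L$ by powers of $(\eta)$ gives a spectral sequence with
$$E_1^{p,q}=\Lambda^p_\eta\otimes H^q(\mathbf a),\qquad d_r:E_r^{p,q}\to E_r^{p+r,\,q-r+1}.$$
Here $d_1$ is multiplication by $\sum f_i\eta_i$. The module $\operatorname{gr}^pZ^j(L)$ consists of the elements of $\Lambda^p_\eta\otimes Z^{j-p}(\mathbf a)$ whose classes are killed by every $d_r$.

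Localize at a prime not containing $K$. There $I=J$, so we can write $f_i=\sum_kb_{ik}a_k$. The automorphism that fixes each $\eta_i$ and sends $\epsilon_k$ to $\epsilon_k+\sum_ib_{ik}\eta_i$ preserves the filtration and carries $\sum a_k\epsilon_k$ to $\theta$. Hence the localized spectral sequence degenerates at $E_1$. It follows that, over $R$, the image of each $d_r$ with $r\ge1$ is killed by a power of $K$.

We claim that every $d_r$ whose target lies in a row $q<j$ is zero. Suppose this holds on all pages before the $r$-th. Differentials never raise $q$, so on those pages all differentials entering or leaving these rows vanish. Thus $E_r^{p,q}=E_1^{p,q}$ for $q<j$. This module has $\Gamma_K=0$, so any $d_r$ mapping to it is zero. The claim follows by induction on $r$.

In total degree $j$, the only outgoing differential that can be nonzero is therefore $d_1:H^j(\mathbf a)\to\Lambda^1_\eta\otimes H^j(\mathbf a)$. Its kernel is $W^j/B^j(\mathbf a)$. ∎

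**Proposition 3.2.** *If $I$ satisfies $(\mathrm D_{s-1})$, then for every $j<s$,*
$$\Gamma_KH^j(\mathbf a)=0,\qquad W^j=Z^j(\mathbf a),\qquad \operatorname{depth}Z^j(\mathbf a)\ge d-j+1 .$$

*Proof.* We use induction on $j$. Since $g\ge1$, we have $Z^0(\mathbf a)=Z^0(\mathbf f)=0$. Let $1\le j<s$.

By (3.1), $Z^j(L)$ has depth $\ge d-j+1$. By Lemma 3.1 and induction, it surjects onto $W^j$ with a kernel of depth $\ge d-j+2$. Hence
$$\operatorname{depth}W^j\ge d-j+1 .$$
By induction, $B^j(\mathbf a)\cong\Lambda_\epsilon^{j-1}/Z^{j-1}(\mathbf a)$ also has depth $\ge d-j+1$. Therefore
$$(0:_{H^j(\mathbf a)}I)=W^j/B^j(\mathbf a)$$
has depth $\ge d-j$. By (F5), its associated primes have height $\le j<s$.

At a prime $P\not\supset I$, the ideal $J_P=K_P$ is either the unit ideal or a complete intersection of height $s$. In both cases $H^j(\mathbf a)_P=0$. So $H^j(\mathbf a)$ is supported on $V(I)$, and it has the same associated primes as $(0:_{H^j(\mathbf a)}I)$. None of these contains $K$, so $\Gamma_KH^j(\mathbf a)=0$.

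Finally, $KI\subset J$ annihilates $H^j(\mathbf a)$. Hence $IH^j(\mathbf a)\subset\Gamma_KH^j(\mathbf a)=0$, which means that $W^j=Z^j(\mathbf a)$. ∎

**Proof of Theorem A(1), (2), (4).** By Proposition 3.2, Lemma 3.1 applies for all $j\le s$. For $j=s$ it gives an exact sequence
$$0\to Y\to Z^s(L)\to K\to0,\qquad \operatorname{depth}Y\ge d-s+2 .$$
Together with (3.2), this proves (1).

By (3.1), $Z^s(L)$ is the direct sum of $Z^s(\mathbf f)$ and a module of depth $\ge d-s+2$. Hence
$$H^i_{\mathfrak m}(Z^s(\mathbf f))\cong H^i_{\mathfrak m}(K)\qquad\text{for }i\le d-s.$$
Both sides vanish for $i=0$, and $H^{i+1}_{\mathfrak m}(K)\cong H^i_{\mathfrak m}(R/K)$ for $i<d-s$. Since $\dim R/K\le d-s$, this proves (2).

For (4), give $\eta_i$ and $\epsilon_k$ the internal degrees $-e_i$ and $-\delta_k$, and choose the $c_{ik}$ homogeneous. Compute $\sum_j\mathrm{HS}_{Z^j(L)}\,y^j$ once from (3.1) and once from Lemma 3.1. This gives
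$$\prod_k(1+z^{-\delta_k}y)\sum_j\mathrm{HS}_{Z^j(\mathbf f)}\,y^j\ \equiv\ \prod_i(1+z^{-e_i}y)\sum_{j\le s}\mathrm{HS}_{W^j}\,y^j\pmod{y^{s+1}} .$$
The formula follows because $\mathrm{HS}_{W^s}=z^{-\sum\delta_k}\,\mathrm{HS}_K$. ∎

**Proof of Corollary 1.1.** Combine Lemma 2.1 and Theorem A. If $J$ were generated by $s-1$ elements, then $K$ would also be an $(s-1)$-residual intersection. It would then have height $s-1$, a contradiction. ∎

**Proof of Corollary 1.2.** One implication is Theorem A(2). For the other, $G_s$ guarantees an $i$-residual intersection for each $g\le i\le s$: take general elements of $\mathfrak mI$ [EU, Lemma 1.1]. Starting from $(\mathrm D_{g-1})$, Theorem A(2) gives $(\mathrm D_g),\dots,(\mathrm D_s)$ in turn. ∎

## 4. The canonical module

We prove Theorem A(3). Put $S_l^*=\operatorname{Hom}_R(S_l,R)$, so that $T_i$ maps $S_l^*$ to $S^*_{l-1}$. For a graded $\Lambda_\eta$-module $V$, let $\mathcal B_j(V)$ be the chain complex with $V^{j-l}\otimes S_l^*$ in degree $l$ and differential $\sum\eta_i\otimes T_i$. Set
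$$\mathcal X_j=\mathcal B_j(Z^\bullet(\mathbf f)),\qquad \mathcal B=\mathcal B_s(Z^\bullet(L)).$$

Under $Z_i\cong Z^{n-i}$, the differential of $\mathcal Z$ is $\sum\eta_i\otimes T_i$, up to sign. So the part of degree $j$ of $\mathbf R\mathrm{Hom}_S(\mathcal Z,\omega_R\otimes S(-n))$ is $\mathbf R\mathrm{Hom}_R(\mathcal X_j,\omega_R)[j-n]$. Thus
$$\Omega_j=\operatorname{Ext}_R^{j-1}(\mathcal X_j,\omega_R),$$
and the action of $T_i$ is induced by its action on $S^*$. For $j\le s$, condition $(\mathrm D_s)$ and (F1) give $\operatorname{depth}\mathcal X_j\ge d-j+1$. By (F3),
$$\operatorname{Ext}^i_R(\mathcal X_j,\omega_R)=0\quad\text{for }i\ge j.\tag{4.1}$$

*First filtration.* Filter $\mathcal B$ by giving weight $p+l$ to $\big((\eta)^p\cap Z^{s-l}(L)\big)\otimes S_l^*$. By Lemma 3.1 and Proposition 3.2, the graded piece of weight $m$ is $\mathcal B_m(\Lambda_\eta)\otimes W^{s-m}$. For $m>0$ the complex $\mathcal B_m(\Lambda_\eta)$ is split exact, since it is dual to a strand of positive degree of the Koszul complex of $T_1,\dots,T_n$. Hence $\mathcal B$ is a resolution of $W^s=K$.

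*Second filtration.* Transport $\mathcal B$ through (3.1). Its differential becomes
$$\sum_i\eta_i\otimes T_i-\sum_k\epsilon_k\otimes\gamma_k,\qquad \gamma_k=\sum_ic_{ik}T_i .$$
The filtration by powers of $(\epsilon)$ has graded pieces $\mathcal X_{s-p}\otimes\Lambda^p_\epsilon$. By (4.1), the subcomplex with $p\ge2$ has $\operatorname{Ext}^i_R(-,\omega_R)=0$ for $i\ge s-2$. Factoring it out therefore does not change $\operatorname{Ext}^{s-1}$. The two remaining pieces give an exact sequence
$$\Omega_{s-1}^{\oplus s}\xrightarrow{\ \pm(\gamma_1,\dots,\gamma_s)\ }\Omega_s\longrightarrow\operatorname{Ext}_R^{s-1}(K,\omega_R)\longrightarrow0 .$$
The form $\gamma_k$ represents $a_k\in\operatorname{Sym}^1(I)$. For $s\ge2$ the last module is $\operatorname{Ext}^s_R(R/K,\omega_R)=\omega_{R/K}$. ∎

## 5. A hypothesis is needed for the generators

Bouça and Hassanzadeh conjectured that $K=\operatorname{Kitt}(J,I)$ for every residual intersection in a Cohen–Macaulay ring [BH, §5].

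**Proposition 5.1.** *There is a $2$-residual intersection in a two-dimensional Cohen–Macaulay local ring with $K\ne\operatorname{Kitt}(J,I)$.*

*Proof.* Let $A=k[[x,y]]$, with fraction field $F$. Take five pairs of variables $\alpha=(a_1,a_2)$, $u_1,u_2,v_1,v_2$, all of degree one. Write $[p,q]$ for the determinant of two pairs, and put $w_i=yu_i-xv_i$.

Let $B$ be the polynomial ring over $F$ in these ten variables, modulo $[\alpha,w_1]$, $[\alpha,w_2]$ and all forms of degree $\ge4$. In $B$ put
$$f_i=[\alpha,u_i]/x=[\alpha,v_i]/y\qquad(i=1,2).$$
Let $R'$ be the $A$-subalgebra generated by the ten variables and $f_1,f_2$. Let $R=\bigcap R'_{\mathfrak p}\subset B$, where $\mathfrak p$ runs over the height one primes of $A$. This is a graded ring with $R_0=A$. It is finite and reflexive over $A$, hence free. So $R$ is a Cohen–Macaulay local ring of dimension two.

Set $J=(a_1,a_2)$ and $I=(f_1,f_2,a_1,a_2)$. Then $x,y\in K$. We show that $x\notin\operatorname{Kitt}(J,I)$. This also shows that $K$ is proper: if $I=J$, the spectral sequence of Lemma 3.1 degenerates and $\operatorname{Kitt}(J,I)=R$.

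Suppose that $x\in\operatorname{Kitt}(J,I)$. Apply (3.2), which holds for any $g$, set $\eta_3=\eta_4=0$, and take a homogeneous component. We obtain pairs $p_1,p_2$ of elements of $R_1$, and an element $b\in R_2$, with
$$[\alpha,p_i]=xf_i,\qquad b\alpha=f_2p_1-f_1p_2 .$$

The first equation says that $[\alpha,p_i-u_i]=0$. Hence
$$p_i\in u_i+\lambda_{i1}w_1+\lambda_{i2}w_2+F\alpha\qquad\text{with }\lambda_{ij}\in F.$$
Multiplying the second equation by $x$ and using Cramer's rule gives $(xb-[p_1,p_2])\alpha=0$. In the polynomial ring, the standard formula for the link of a complete intersection gives
$$([\alpha,w_1],[\alpha,w_2]):(a_1,a_2)=([\alpha,w_1],[\alpha,w_2],[w_1,w_2]).$$
Therefore
$$xb-[p_1,p_2]=\lambda[w_1,w_2]\qquad\text{for some }\lambda\in F.\tag{5.1}$$

Now set $\alpha=0$. This maps $R'$, and hence $R$, into the truncated polynomial ring over $A$ in the remaining eight variables. Comparing coefficients gives $x\lambda_{ij},y\lambda_{ij}\in A$ and $x^2\lambda,y^2\lambda\in A$. Thus $\lambda_{ij},\lambda\in A$. Reducing (5.1) further modulo $(x,y)$ gives $[u_1,u_2]=0$ as a polynomial over $k$, which is false. ∎

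## 6. Duality

In this section $R$ is Gorenstein, and we work in its derived category.

### A duality for every ideal

Let $a_1,\dots,a_s$ generate an arbitrary proper ideal $J$ of height $g$, and put $t=s-g$. Their Koszul chain complex $C$ has homology only in degrees $0,\dots,t$. Put
$$X^\dagger=\mathbf R\mathrm{Hom}_R(X,R)[s],\qquad\text{so that}\qquad H_i(X^\dagger)=\operatorname{Ext}_R^{s-i}(X,R).$$
Then $X^{\dagger\dagger}\cong X$ and $C^\dagger\cong C$. Fact (F3) becomes
$$\operatorname{depth}X\ge c\iff H_i(X^\dagger)=0\ \text{ for }i<s-d+c.\tag{6.1}$$

Write $X_{\ge u}\to X\to X_{<u}$ for the canonical truncation triangle. Its outer terms retain the homology of $X$ in the indicated degrees. For $u,v\ge1$ with $u+v=t+1$, define
$$M_u=\big((C_{<v})^\dagger\big)_{<u}.$$
Let $\beta$ be the map $C\cong C^\dagger\to(C_{\ge v})^\dagger$.

**Proposition 6.1.**

1. *There is a triangle $M_u\to C_{<u}\xrightarrow{\psi}(C_{\ge v})^\dagger$, where $\psi$ composed with $C\to C_{<u}$ is $\beta$.*
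2. *$M_u^\dagger\cong M_v$.*
3. *$J$ is strongly Cohen–Macaulay if and only if $M_u=0$ for $1\le u\le t$.*

*Proof.* (1) Consider the triangle
$$(C_{<v})^\dagger\to C\xrightarrow{\ \beta\ }(C_{\ge v})^\dagger .\tag{6.2}$$
By (F4), its third term has no homology in degrees $>s-v-g=u-1$. So its first map is an isomorphism on $H_i$ for $i\ge u$. The composite
$$\big((C_{<v})^\dagger\big)_{\ge u}\to(C_{<v})^\dagger\to C$$
therefore identifies its source with $C_{\ge u}$. The octahedral axiom for this composite gives (1).

(2) Dualizing (1) gives a triangle
$$C_{\ge v}\xrightarrow{\ \psi^\dagger\ }(C_{<u})^\dagger\to M_u^\dagger.$$
The composite of $\psi^\dagger$ with $(C_{<u})^\dagger\to C^\dagger$ is $\beta^\dagger$, which is an isomorphism on $H_i$ for $i\ge v$. So is the map $(C_{<u})^\dagger\to C^\dagger$, by the argument in (1) with $u$ and $v$ exchanged. Hence $\psi^\dagger$ identifies $C_{\ge v}$ with $((C_{<u})^\dagger)_{\ge v}$, and its cone is $M_v$.

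(3) By (6.1), $M_u=0$ if and only if
$$\operatorname{depth}C_{<v}\ge d-g-v+1.$$
If $J$ is strongly Cohen–Macaulay, this holds by (F1).

Conversely, suppose it holds for $1\le v\le t$. It also holds for $v=0$ and $v=t+1$, where $C_{<v}$ is $0$ and $C$ respectively. The triangles $H_q(C)[q]\to C_{<q+1}\to C_{<q}$ then give $\operatorname{depth}H_q(C)\ge d-g$ for all $q$. ∎

### Comparison with powers

Let $R=I_0\supset I_1\supset\cdots$ be ideals with $JI_j\subset I_{j+1}$, and put $I_j=R$ for $j<0$. Let $F_u\subset C$ be the subcomplex with terms $I_{u-i}C_i$. Put
$$Q_u=C/F_u,\qquad N_u=(F_u)_{<u}.$$
Since $(F_u)_{\ge u}=C_{\ge u}$, there is a triangle
$$N_u\to C_{<u}\to Q_u.\tag{6.3}$$
The complex $N_u$ has no homology in negative degrees, and $H_0(N_u)=I_u/JI_{u-1}$.

We say that the filtration satisfies $(\mathrm P_u)$ if $\operatorname{depth}R/I_j\ge d-g-j+1$ for $1\le j\le u$. This condition localizes by (F5). By (F1), it implies
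$$\operatorname{depth}Q_u\ge d-g-u+1.\tag{6.4}$$

**Lemma 6.2.** *Let $1\le u\le t$. Suppose that $(\mathrm P_u)$ holds and that $M_u$ and $N_u$ vanish in codimension $<g+u$. Then $N_u\cong M_u$.*

*Proof.* By (F4), $N_u^\dagger$ has homology only in degrees $\le s-g-u=v-1$. Hence
$$\operatorname{Hom}\big(N_u,(C_{\ge v})^\dagger\big)=\operatorname{Hom}(C_{\ge v},N_u^\dagger)=0.$$
By (6.3), $\psi$ factors through a map $\rho:Q_u\to(C_{\ge v})^\dagger$. Complete it to a triangle
$$X\to Q_u\xrightarrow{\ \rho\ }(C_{\ge v})^\dagger.$$
In codimension $<g+u$, both $\psi$ and $C_{<u}\to Q_u$ are isomorphisms, so $X$ vanishes there. The composite $C\to Q_u\to(C_{\ge v})^\dagger$ is $\beta$. By (6.2) and the octahedral axiom, there is a triangle
$$F_u\to(C_{<v})^\dagger\to X.\tag{6.5}$$
It suffices to prove that $X=0$, since truncating (6.5) then gives $N_u\cong M_u$.

Suppose that $X\neq0$. Localize at a minimal prime of its support, of height $h$, keeping the integers $g,s,u,v$ fixed. Then $X$ has homology of finite length, and
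$$c:=h-g-u+1=h-s+v\ge1.$$
Both $Q_u$ and $(C_{\ge v})^\dagger$ have depth $\ge c$, by (6.4) and (6.1). Hence $\operatorname{depth}X\ge c$, and (F2) gives $H_i(X)=0$ for $i>-c$.

On the other hand, $C_{<v}$ is represented by the complex
$$0\to B_{v-1}(\mathbf a)\to C_{v-1}\to\dots\to C_0\to 0.$$
Its terms have positive depth and lie in degrees $\le v$. So $\operatorname{depth}C_{<v}\ge1-v$, and (6.1) gives $H_i((C_{<v})^\dagger)=0$ for $i\le-c$. Since $F_u$ has no homology in negative degrees, (6.5) gives $H_i(X)=0$ for $i\le-c$. Thus $X=0$, a contradiction. ∎

**Corollary 6.3.** *Suppose that $(\mathrm P_{\max\{u,v\}})$ holds and that $M_u,N_u,N_v$ vanish in codimension $<s$. Then $I_u/JI_{u-1}$ and $I_v/JI_{v-1}$ are zero or Cohen–Macaulay of codimension $s$, and $\operatorname{Ext}^s_R(-,R)$ exchanges them.*

*Proof.* The complex $M_v\cong M_u^\dagger$ also vanishes in codimension $<s$. Since $g+u\le s$ and $g+v\le s$, Lemma 6.2 gives
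$$N_u\cong M_u\cong M_v^\dagger\cong N_v^\dagger.$$
The left side has homology only in degrees $\ge0$. By (F4), the right side has homology only in degrees $\le0$. So $N_u$ is the module $I_u/JI_{u-1}$, and likewise for $v$. The displayed isomorphism now says that $\operatorname{Ext}^i_R(N_v,R)$ is $N_u$ for $i=s$ and zero otherwise. The same holds with $u$ and $v$ exchanged. ∎

### The case $I=J$

To verify the hypotheses of Corollary 6.3 we must work at primes where $I=J$. In the next two results, $I=J$ and $I_j=I^j$. We use the following theorem of Herzog, Simis and Vasconcelos [HSV].

> **(HSV)** Let $I$ be a strongly Cohen–Macaulay ideal of positive height in a Gorenstein local ring, satisfying $G_\infty$. Then the approximation complex $\mathcal Z$ of any generating set resolves the Rees algebra of $I$, and the associated graded ring of $I$ is Gorenstein.

**Lemma 6.4.** *Let $I=J$ be strongly Cohen–Macaulay. Then $N_u=0$ in each of the following cases:*

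1. *$I$ satisfies $G_\infty$;*
2. *$I$ satisfies $G_{g+u-1}$ and $(\mathrm P_u)$.*

*Proof.* (1) Let $S'=R[T_1,\dots,T_s]$ act on the Rees algebra $\mathcal R$ through the generators $a_k$. For $i<u$, the module $H_i(N_u)$ is the part of degree $u$ of $\operatorname{Tor}_i^{S'}(\mathcal R,R)$. The terms $Z_i\otimes S'(-i)$ of $\mathcal Z$ are acyclic for $-\otimes_{S'}R$. By (HSV), this Tor module is therefore concentrated in degree $i$. So $N_u=0$.

(2) Suppose that $N_u\ne0$, and localize at a minimal prime of its support, of height $h$. This prime contains $I$. If $h\le g+u-2$, the localized ideal satisfies $G_\infty$, which contradicts (1).

Otherwise $C_{<u}$ and $Q_u$ both have depth $\ge h-g-u+1\ge0$, by (F1) and (6.4). By (6.3), $\operatorname{depth}N_u\ge0$. By (F2), $N_u$ has homology only in degree zero. But $H_0(N_u)=I^u/JI^{u-1}=0$, a contradiction. ∎

**Proposition 6.5.** *If $\mu(I)\le d+1$ and $I$ satisfies $G_d$ and $(\mathrm P_{d-g})$, then $I$ is strongly Cohen–Macaulay.*

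*Proof.* We use induction on $d$. The case $d=g$ is trivial. If $d>g$, then $R/I$ is Cohen–Macaulay, so $I_P$ has height $g$ for each prime $P\supset I$. For $P\ne\mathfrak m$, the ideal $I_P$ satisfies $G_\infty$, and it is strongly Cohen–Macaulay by induction.

Generate $I=J$ by $s=d+1$ elements, so that $t=d-g+1\ge2$. By Proposition 6.1(3) and Lemma 6.4(1), all $M_u$ and $N_u$ have homology of finite length. Lemma 6.2 gives
$$M_u\cong N_u\qquad\text{for }1\le u\le t-1.$$
These complexes have homology only in degrees $\ge1$, because $I=J$.

Now $N_1\cong I/J=0$. Hence $M_1=0$, and so $M_t\cong M_1^\dagger=0$. If $2\le u\le t-1$, then also $2\le v\le t-1$. By (F4), $\operatorname{Ext}^i_R(M_v,R)=0$ for $i<d+1=s$. So $M_u\cong M_v^\dagger$ has homology only in degrees $\le0$, and therefore $M_u=0$. Proposition 6.1(3) finishes the proof. ∎

**Proof of Theorem B.** In both cases $R/I$ is Cohen–Macaulay. At every prime $P$ of height $<s$ we have $I_P=J_P$.

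We first show that (1) implies (2). Let $P\supset I$ have height $h<s$. If $h\le s-2$, then $\mu(I_P)\le h$ by $G_{s-1}$. If $h=s-1$, then $\mu(I_P)=\mu(J_P)\le h+1$. Moreover $I_P$ satisfies $G_h$ and $(\mathrm P_{h-g})$. By Proposition 6.5, it is strongly Cohen–Macaulay. The other conditions in (2) hold because $w\le t$.

Now assume (2), and take $I_j=I^j$. By Proposition 6.1(3) and Lemma 6.4(2), the complexes $M_u,N_u,N_v$ vanish at all primes $P\supset I$ of height $<s$. At the other primes of height $<s$ they vanish because $I_P=J_P=R_P$. So Corollary 6.3 gives the duality.

In case (1) we may take $u=1$. The nonzero module $I/J$ then has codimension $s$, so $\operatorname{ht}K=s$. For every $R/K$-module $M$ we therefore have $\operatorname{Ext}^s_R(M,R)\cong\operatorname{Hom}_R(M,\omega_{R/K})$. ∎

**Remark 6.6.** Corollary 6.3 also applies to other filtrations. Suppose that $R/I$ is Cohen–Macaulay of dimension two, that $I$ is a complete intersection on the punctured spectrum, and that $s=d$. Taking $I_j$ to be the saturation of $I^j$ shows that $I/J$ is dual to $(I^2)^{\rm sat}/JI$. For the rational normal quartic, this identifies the dual of $I/J$, which [EU, Example 6.6] shows is not $I^2/JI$.

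## 7. The Jacobian determinant

We use Kunz's regular differential forms [KW], [L]. Let $B$ be a domain essentially of finite type over $k$, whose fraction field has transcendence degree $d$. There is a canonical module $\omega_B$, contained in the space of rational $d$-forms, with the following properties.

- It is compatible with localization and with $k$-isomorphisms.
- It contains $db_1\wedge\dots\wedge db_d$ for all $b_i\in B$, and these forms generate it if $B$ is smooth.
- Suppose that $B=B'[Y_1,\dots,Y_g]/(h_1,\dots,h_g)$, where $B'\subset B$ is smooth and has the same fraction field. If $\xi$ generates $\omega_{B'}$, then $\xi/\det(\partial h_i/\partial Y_j)$ generates $\omega_B$.

**Proof of Theorem C.** *Step 1: $\Delta\in I^{t+1}R_P$ for every homogeneous prime $P\ne\mathfrak m$.*

We may assume that $I\subset P$ and $x_d\notin P$. Then $t\ge1$, so $R/I$ is Cohen–Macaulay and $I_P$ has height $g$. The ideal $I_P=J_P$ satisfies $G_\infty$, and it is strongly Cohen–Macaulay by Proposition 6.5.

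Let $A$ be the local ring of $\operatorname{Proj}R$ at $P$. Put
$$y_j=x_j/x_d,\qquad \xi=dy_1\wedge\dots\wedge dy_{d-1},\qquad b_i=a_i/x_d^\delta,\qquad \mathfrak b=(b_1,\dots,b_d)\subset A.$$
The ring $R_P$ is the localization of $A[x_d]$ at $\mathfrak m_AA[x_d]$. So $\mathfrak b$ is also strongly Cohen–Macaulay of height $g$ and satisfies $G_\infty$.

Consider the extended Rees algebra $B=A[\mathfrak bT,T^{-1}]$. The quotient $B/(T^{-1})$ is Gorenstein by (HSV), and $B[T]=A[T,T^{-1}]$ is regular. Hence $B$ is Gorenstein, and $\omega_B$ is invertible.

The module $\omega_B$ is graded, because it is stable under $T\mapsto\lambda T$ for all $\lambda\in k^\times$. Since $B$ has a unique maximal homogeneous ideal, $\omega_B$ is free on a homogeneous generator. Comparing with $A[T,T^{-1}]$ shows that
$$\omega_B=B\cdot T^m\,\xi\wedge\frac{dT}{T}\qquad\text{for some }m\in\mathbb Z .$$

To find $m$, localize at a minimal prime $\mathfrak p$ of $\mathfrak b$. By $G_\infty$, the ideal $\mathfrak b_{\mathfrak p}$ is generated by a regular sequence $r_1,\dots,r_g$. With $\tau=T^{-1}$, we have
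$$B_{\mathfrak p}=A_{\mathfrak p}[\tau][Y_1,\dots,Y_g]/(\tau Y_1-r_1,\dots,\tau Y_g-r_g).$$
Its module of regular forms is generated by $\xi\wedge d\tau/\tau^g=-T^{g-1}\xi\wedge dT/T$. Since $\tau$ is not a unit of $B_{\mathfrak p}$, we get $m=g-1$.

Let $D$ be the determinant whose $i$-th row is $(\partial b_i/\partial y_1,\dots,\partial b_i/\partial y_{d-1},\,b_i)$. The elements $b_iT$ lie in $B$, so
$$d(b_1T)\wedge\dots\wedge d(b_dT)=D\,T^d\,\xi\wedge\frac{dT}{T}$$
lies in $\omega_B$. Hence $DT^{d-g+1}\in B$, which means that $D\in\mathfrak b^{t+1}$. By Euler's formula, $\Delta/x_d^{d(\delta-1)}=\delta D$. This completes Step 1.

*Step 2.* We conclude as in [EU, Theorem 7.10], using two facts that hold under our hypotheses:

- The socle of $R/JI^t$ equals that of $I^{t+1}/JI^t$. It is one-dimensional and lies in degree $d(\delta-1)$ [EU, Theorem 7.2 and Remark 4.4].
- If $\Delta\in I^{t+1}$, then $\Delta$ generates this socle [EU, Theorem 7.8]. That result is stated for general generators of $J$, but a constant change of generators only multiplies $\Delta$ by a nonzero scalar.

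The ideals $I^{t+1}$ and $JI^t$ agree away from $\mathfrak m$. By Step 1, the class of $\Delta$ lies in the finite length module $H^0_{\mathfrak m}(R/JI^t)$. By the first fact, the top degree of this module is $d(\delta-1)=\deg\Delta$, and its part in that degree is contained in $I^{t+1}/JI^t$. Hence $\Delta\in I^{t+1}$, and the second fact finishes the proof. ∎
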